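\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\title{Ramanujan Graphs in Time $n^{11/5}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}

\begin{document}
\maketitle

\begin{abstract}
Cohen \cite{cohen} showed that bipartite Ramanujan multigraphs of all degrees and all sizes can be computed in deterministic polynomial time, with a large exponent. We compute them deterministically in $n^{11/5}(d\log n)^{O(1)}$ bit operations, where $d$ is the degree and $n$ is the number of vertices on each side. The algorithm never forms an expected characteristic polynomial or a dense $n\times n$ matrix, and it does not use fast matrix multiplication. It maintains an inequality between three traces of a resolvent, and this same inequality is what makes its linear systems cheap to solve.
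\end{abstract}

\section{Introduction}

A $d$-regular bipartite multigraph is \emph{Ramanujan} if its adjacency eigenvalues, apart from one copy each of $d$ and $-d$, lie in $[-2\sqrt{d-1},2\sqrt{d-1}]$. By the Alon--Boppana theorem, no smaller interval is possible for arbitrarily large graphs. The arithmetic constructions \cite{lps,margulis,morgenstern} are very efficient, but they require $d-1$ to be a prime power and give only special sizes.

Marcus, Spielman and Srivastava used interlacing families to prove existence for all degrees \cite{mss1}, and then for all degrees and sizes \cite{mss4}; see also \cite{hps}. Cohen \cite{cohen} made the second result algorithmic, and Gribinski and Marcus \cite{gm} extended his algorithm to a class of biregular graphs. Cohen does not state an exponent. As described, his algorithm examines on the order of $dn^2$ nodes of an interlacing family, and at each one it expands a determinant with on the order of $n^3$ coefficients.

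Recent work has found other polynomial time constructions. Jadbabaie, Saberi and Sra \cite{jss} find a Ramanujan 2-lift of a regular bipartite graph with $O(n^3)$ expected vertex insertions. Xu \cite{xu} derandomizes their algorithm, with a bound of $n^{10}$ bit operations up to logarithmic factors. For fixed $d$ and large even orders, \cite{openai} constructs simple non-bipartite Ramanujan graphs, with an exponent that may depend on $d$. A large random regular graph of fixed degree is Ramanujan with probability about $0.69$ \cite{hmy}, but sampling one gives no guarantee. To our knowledge, no deterministic construction for all degrees was known to run in even subcubic time.

We write $\Ot(\cdot)$ to hide factors of $(d\log 2n)^{O(1)}$, where the exponent is an absolute constant. Running times count bit operations on a random access machine.

\begin{theorem}\label{main}
There is a deterministic algorithm that, given any $d\ge3$ and $n\ge1$, outputs a $d$-regular bipartite Ramanujan multigraph with $n$ vertices on each side in time $\Ot(n^{11/5})$. The same can be done in time $\Ot(n^{9/4})$ and space $\Ot(n)$.
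\end{theorem}

We add the vertices of one side one at a time. In place of the expected characteristic polynomial of the whole remaining construction, we keep a barrier condition in the spirit of \cite{bss,finiteconv}. It involves three traces of the inverse of a single matrix $H$, which is sparse up to a low rank term, and it is preserved with no loss in the eigenvalue bound. Interlacing is needed only to choose the $d$ neighbors of one new vertex. This choice reduces to $\Ot(1)$ linear systems in $H$.

The matrix $H$ may have condition number of order $n$. However, the barrier condition includes $\tr H^{-1}\le4n$. We deduce that increasing only $\Ot(n\kappa)$ diagonal entries, which we find deterministically, raises the least eigenvalue to order $\kappa$. A system can then be solved in time $\Ot(n\kappa^{-1/2}+n^2\kappa^2)$, and $\kappa\approx n^{-2/5}$ gives the theorem. Trading a low rank correction against an iteration count is a familiar idea; see \cite{mnsuw} for its use in randomized spectrum estimation.

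The result falls short of the ideal, which would be nearly linear time. Each of our $n-1$ steps looks at every vertex, so the method as it stands cannot go below $n^2$. As in \cite{cohen}, the output is bipartite and may have repeated edges. We have not optimized the dependence on $d$.

\section{Interlacing Families}

A \emph{random swap} is a random permutation matrix that equals a given transposition with some probability and equals the identity otherwise. We use the following facts.

\begin{theorem}[Theorem 3.3, Lemma 3.5 and Lemma 2.2 of \cite{mss4}]\label{mss}
\leavevmode
\begin{enumerate}
\item If $A_1,A_2$ are symmetric and $\pi$ is a product of independent random swaps, then the polynomial $\E\det(yI-A_1-\pi A_2\pi^T)$ is real-rooted.
\item A uniformly random permutation is a product of independent random swaps.
\item If all convex combinations of two monic polynomials of the same degree are real-rooted, then they have a common interlacing. In particular, the second largest root of either is at most the largest root of the other.
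\end{enumerate}
\end{theorem}

We need a rectangular form of the first part.

\begin{lemma}\label{rect}
Let $F$ and $W$ be symmetric, let $S$ be any real matrix of compatible size, and let $\pi$ be a product of independent random swaps. Then $\E\det(yI+F-S\pi W\pi^TS^T)$ is real-rooted.
\end{lemma}
\begin{proof}
After shifting $y$ we may assume $F\succ0$. For $\eta>0$, put $Z=(I\ \ \eta S)$, $W'=0\oplus\eta^{-2}W$ and $X=Z^TF^{-1}Z$, and let $\pi$ act on the second block. Then
\[
\det\big(y(I+\eta^2SS^T)+F-S\pi W\pi^TS^T\big)=\det F\cdot\det\big(I+X(yI-\pi W'\pi^T)\big).
\]
Replace $X$ by the positive definite matrix $X'=X+\eta'I$. The right side becomes a constant times $\det(yI+X'^{-1}-\pi W'\pi^T)$, whose expectation is real-rooted by Theorem~\ref{mss}. Let $\eta'\to0$ and then $\eta\to0$. A nonzero limit of real-rooted polynomials of bounded degree is real-rooted.
\end{proof}

The next lemma lets us descend an interlacing family by evaluating its polynomials at just one point.

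\begin{lemma}\label{descend}
Let $q_1,\dots,q_k$ have the same degree and the same positive leading coefficient, and suppose that every convex combination of two of them is real-rooted. If their average is positive on $[0,\infty)$ and $q_i(0)>0$, then $q_i$ is positive on $[0,\infty)$.
\end{lemma}
\begin{proof}
This is clear in degree at most one. Otherwise, let $r$ be the largest of their second largest roots. By Theorem~\ref{mss}, $r$ lies between the top two roots of each polynomial, so each is nonpositive at $r$. Hence $r<0$. Thus $q_i$ has at most one root in $[0,\infty)$, counted with multiplicity, and $q_i(0)>0$ rules that root out.
\end{proof}

Finally, we use a quadrature formula of the kind in \cite{mss4}, with the proof by exterior powers from \cite{hps}.

\begin{lemma}\label{quad}
Let $X$ and $W$ be symmetric operators on the zero-sum subspace of $\R^{m+1}$, with eigenvalues $x_1,\dots,x_m$ and $w_1,\dots,w_m$. For uniformly random permutations $\pi$ of $m+1$ points and $\sigma$ of $m$ points,
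\[
\E\det(I-X\pi W\pi^T)=\E\prod_{i=1}^m(1-x_iw_{\sigma(i)}).
\]
\end{lemma}
\begin{proof}
The determinant is $\sum_k(-1)^k\tr\big(\wedge^kX\cdot\wedge^k(\pi W\pi^T)\big)$. The exterior powers of the standard representation are irreducible \cite[Proposition 3.12]{fh}. By Schur's lemma, $\E\wedge^k(\pi W\pi^T)$ is therefore the scalar $e_k(w)/\binom mk$, where $e_k$ is the elementary symmetric polynomial. So both sides equal $\sum_k(-1)^ke_k(x)e_k(w)/\binom mk$.
\end{proof}

\section{The Stub Interlacing Family}\label{sec:family}

The case $n=1$ is trivial, so assume $n\ge2$. Let $U\subset\R^n$ be the zero-sum subspace and $\Pi$ the orthogonal projection onto it. Determinants, inverses and matrix inequalities for $n\times n$ matrices are always taken on $U$, and inverses are extended by zero on the constant vectors. Set
\[
\theta=\frac{4(d-1)}d,\qquad g=\frac2d,\qquad w=\frac d{2(d-2)},\qquad \psi_N=wN+\frac d2.
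\]

Give each of the $n$ left vertices $d$ \emph{stubs}. A \emph{state} consists of $j\le n-1$ right vertices, each attached to $d$ of the stubs, with no stub used twice. Let $B$ be its $n\times j$ biadjacency matrix. The vector $\delta=d\one-B\one$ counts the free stubs at each left vertex, and there are $N=d(n-j)$ free stubs in all. For a free stub $a$ at vertex $v$, let $s_a=\Pi(e_v-\delta/N)$. Let $S$ be the matrix with these columns, so that $S\one=0$. Define
\[
D=SS^T=\Pi\Big(\diag\delta-\frac{\delta\delta^T}N\Big)\Pi,\qquad
F=\theta I-\Pi\Big(\frac{BB^T}d+\frac{\delta\delta^T}N\Big)\Pi,\qquad H=F-gD.
\]
The term $gD$ stands in for the right vertices that are still missing.

\begin{definition}
Put $\Lambda=3n+j$. A state is \emph{good} if $H\succ0$ and, with $G=H^{-1}$,
\begin{equation}\label{good}
\alpha:=\psi_N-\tr(DG)>0,\qquad \beta:=\Lambda-\tr G>0,\qquad \alpha\beta>\tr(DG^2).
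\end{equation}
\end{definition}

In particular, a good state has $\tr G\le4n$ and $H\preceq4I$.

\begin{lemma}\label{ends}
The empty state is good. Given a good state with $j=n-1$, attaching a last right vertex to the $d$ free stubs produces a Ramanujan multigraph.
\end{lemma}
\begin{proof}
For $j=0$ we have $D=dI$ and $G=wI$ on $U$. Then $\alpha>wd$, and $\beta>(n-1)w$ because $w\le3/2$. So $\alpha\beta>d(n-1)w^2=\tr(DG^2)$.

For $j=n-1$, the final biadjacency matrix is $\bar B=(B\ \ \delta)$ and $N=d$. Hence $\theta I-\bar B\bar B^T/d=F\succeq H\succ0$ on $U$. All nontrivial singular values of $\bar B$ are therefore less than $\sqrt{d\theta}=2\sqrt{d-1}$.
\end{proof}

To bring in interlacing, we encode goodness in a polynomial. Let
\[
p(z,y)=\det(H-zD+yI),\qquad Q(y)=(\Lambda-\partial_y)(\psi_N+\partial_z)\,p(z,y)\big|_{z=0}.
\]
The polynomial $Q$ has degree $n-1$ and leading coefficient $\Lambda\psi_N$. Differentiating the determinant gives
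\begin{equation}\label{Qformula}
Q(y)=\det(H+yI)\cdot\big(\alpha\beta-\tr(DG^2)\big),
\end{equation}
where $G$, $\alpha$ and $\beta$ are computed with $H+yI$ in place of $H$.

\begin{lemma}\label{equiv}
A state is good if and only if $Q$ is positive on $[0,\infty)$. In that case \eqref{good} holds for $H+yI$ for all $y\ge0$.
\end{lemma}
\begin{proof}
If $H\succ0$, then $\tr G$, $\tr(DG)$ and $\tr(DG^2)$ are nonincreasing in $y\ge0$. So the inequalities of a good state persist for all $y\ge 0$, and $Q>0$ there.

Conversely, suppose $Q>0$ on $[0,\infty)$. Let $y_0\ge0$ be the infimum of those $y\ge0$ for which $H+yI\succ0$ and \eqref{good} holds. All large $y$ qualify. For $y>y_0$ we have $H+yI\succeq I/\Lambda$, so $H+y_0I\succ0$ and $\alpha,\beta\ge0$ at $y_0$. Now $Q(y_0)>0$ makes all three inequalities strict at $y_0$. Since they are open conditions, $y_0=0$.
\end{proof}

Suppose $j\le n-2$, so that $N\ge2d$. Each set $A$ of $d$ free stubs gives a \emph{child} state, whose data we mark with the subscript $A$. Let $f_A$ be the unit vector along $\one_A-(d/N)\one$, and let $P_A$ be the orthogonal projection onto the zero-sum vectors supported off $A$. Then
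\begin{equation}\label{child}
F_A=F-Sf_Af_A^TS^T,\qquad D_A=SP_AS^T.
\end{equation}
The second formula holds because the child's vector for a stub $c\notin A$ is $SP_Ae_c$. For the first, let $b$ be the new column of $B$. Then $S\one_A=\Pi(b-d\delta/N)$, and
\[
\frac{bb^T}d+\frac{(\delta-b)(\delta-b)^T}{N-d}-\frac{\delta\delta^T}N=\frac N{d(N-d)}\Big(b-\frac{d\delta}N\Big)\Big(b-\frac{d\delta}N\Big)^T.
\]

The main fact about the barrier is that it survives averaging over the children. We prove this in the appendix.

\begin{theorem}\label{average}
For a good state with $j\le n-2$ and a uniformly random $A$, the polynomial $\E Q_A$ is positive on $[0,\infty)$, and $\E Q_A(0)\ge\det H/(256n)$.
\end{theorem}

For a set $J$ of at most $d$ free stubs, let $Q_J$ be the average of $Q_A$ over all $A\supseteq J$. When $|J|<d$, it is also the average of $Q_{J+a}$ over $a\notin J$. We call these polynomials the Stub Interlacing Family of the state. The name is justified by the following lemma.

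\begin{lemma}\label{family}
If $|J|<d$ and $a,a'\notin J$, then every convex combination of $Q_{J+a}$ and $Q_{J+a'}$ is real-rooted.
\end{lemma}
\begin{proof}
Put $\zeta=(N-d)/\psi_{N-d}$. For $c\notin A$, let $W_{A,c}=f_Af_A^T+gP_A+\zeta P_Ae_ce_c^TP_A$. The determinant is affine along a rank one direction, so \eqref{child} gives
\[
(\psi_{N-d}+\partial_z)\,p_A\big|_{z=0}=\psi_{N-d}\,\E_c\det(yI+F-SW_{A,c}S^T),
\]
where $c$ is uniform among the free stubs outside $A$. Fix $A\supseteq J+a$ and $c\notin A$. Since $\pi W_{A,c}\pi^T=W_{\pi A,\pi c}$,
\[
Q_{J+a}=\psi_{N-d}\,(\Lambda+1-\partial_y)\,\E\det(yI+F-S\pi W_{A,c}\pi^TS^T),
\]
where $\pi$ is a uniform permutation of the free stubs outside $J+a$. Multiplying $\pi$ on the left by a random swap of $a$ and $a'$ yields any desired convex combination with $Q_{J+a'}$. Now apply Lemma~\ref{rect}, and recall that $\Lambda+1-\partial_y$ preserves real-rootedness.
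\end{proof}

We can now state the algorithm. Start with the empty state. To take a \emph{step}, start with $J=\emptyset$ and, $d$ times, add to $J$ a stub $a$ such that
\begin{equation}\label{rule}
Q_{J+a}(0)\ge Q_J(0)-\frac{\det H}{512nd}.
\end{equation}
By Theorem~\ref{average}, $Q_J(0)$ stays positive throughout the step. By Lemmas~\ref{descend} and~\ref{family}, $Q_J$ then stays positive on $[0,\infty)$. So the resulting child is good, by Lemma~\ref{equiv}. After $n-1$ steps, Lemma~\ref{ends} gives a Ramanujan multigraph.

To satisfy \eqref{rule}, it is enough to compute $Q_{J+a}(0)/\det H$ for every $a$ to within $1/(1024nd)$, and to take the largest computed value. The rest of the paper does this quickly.

\section{Simplifying the Problem}\label{sec:simplify}

In this section we reduce a step to a few linear systems. We count arithmetic operations for now, and deal with rounding in the next section. The basic tool is a way to update the diagonal of a matrix power.

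\begin{lemma}\label{diag}
Let $Z$ and $Z'$ be $N\times N$ matrices over a commutative ring, with $Z'-Z=V_1V_2^T$ for given $N\times r$ matrices $V_1,V_2$. The diagonal of $Z'^k-Z^k$ can be computed with $O(kr)$ products of $Z'$ or $Z^T$ with a vector and $O(krN)$ further operations.
\end{lemma}
\begin{proof}
Use $Z'^k-Z^k=\sum_{i=0}^{k-1}(Z'^iV_1)\big((Z^T)^{k-1-i}V_2\big)^T$.
\end{proof}

Only four Taylor coefficients of $p_A$ enter $Q_A(0)$, so we work over the ring $\mathcal R=\R[z,y]/(z^2,y^2)$. Over this ring, put
\[
\mathcal G=(H-zD+yI)^{-1}=G+zGDG-yG^2-zy(GDG^2+G^2DG),\qquad X=S^T\mathcal GS.
\]
Multiplying a vector by $S$, $S^T$, $D$ or $H$ takes $O(nd)$ operations. Multiplying by $\mathcal G$ or $X$ takes, in addition, $O(1)$ multiplications by $G$.

We store $\tr G$ and the diagonals of $X^k$ for $k\le d+1$. The coefficients of $\tr X$ include $\tr(DG)$ and $-\tr(DG^2)$, so we also know
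\[
p/\det H=1-z\tr(DG)+y\tr G+zy\big(\tr(DG^2)-\tr(DG)\tr G\big).
\]
In the empty state $\mathcal G$ is a scalar on $U$ and $(S^TS)^2=dS^TS$, so the stored data are explicit.

\begin{lemma}\label{step}
A step can be taken, and the stored data updated, with $\Ot(n)$ arithmetic operations and $\Ot(1)$ multiplications by $G$ for the state and for its chosen child.
\end{lemma}
\begin{proof}
Put $g'=g+z$ and $\omega=(N-g'd)/(N-d)$. The projection onto the zero-sum subspace of $\R^N$ is $f_Af_A^T+P_A+\diag\one_A-\one_A\one_A^T/d$. Combining this with \eqref{child} and $S\one=0$ gives
\begin{equation}\label{rankd}
H_A-zD_A=H-zD-SK_AS^T,\qquad K_A=\frac\omega d\one_A\one_A^T-g'\diag\one_A.
\end{equation}
Let $X[A]$ denote the principal submatrix on $A$, and let $Z=I+g'X[A]$. It is invertible over $\mathcal R$, since its constant part is positive definite. Using $X[A]Z^{-1}=(I-Z^{-1})/g'$, we get
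\[
\frac{p_A}p=\det\Big(Z-\frac\omega d\one\one^TX[A]\Big)=\det Z\cdot\Big(1-\frac\omega{g'}+\frac\omega{g'd}\one^TZ^{-1}\one\Big)=\det Y[A+0].
\]
Here $Y$ is the following matrix, which has one extra index $0$ and does not depend on $A$:
\[
Y=\begin{pmatrix}I+g'X&-\one\\[2pt] \frac\omega{g'd}\one^T&1-\frac\omega{g'}\end{pmatrix}.
\]
So $Q_{J+a}(0)/\det H$ is a known linear function of the four coefficients of
\begin{equation}\label{minors}
\sum_{A\supseteq J+a,\ |A|=d}\det Y[A+0].
\end{equation}

Sums of minors like this one arise in derandomized volume sampling \cite{dr}. We compute it for all $a$ at once. Let $T$ be diagonal, with a variable $t'$ on $J+0$ and a variable $t$ elsewhere. Expanding in principal minors,
\[
\det(I+TY)\cdot\big(I-(I+TY)^{-1}\big)_{aa}=\sum_{A'\ni a}\det T[A']\det Y[A'].
\]
The coefficient of $t'^{|J|+1}t^{d-|J|}$ is \eqref{minors}. We may therefore discard all terms of total degree above $d+1$ in $t,t'$. The inverse is then a finite geometric series, and the determinant is $\exp\tr\log(I+TY)$ with both series finite. So we need only the diagonals of $(TY)^k$ for $k\le d+1$.

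The matrix $TY$ differs from $t(I+g'X)\oplus0$ only in the rows of $J+0$ and in column $0$. We know the diagonals of the powers of the latter matrix, so Lemma~\ref{diag} applies with $r\le d+1$. Our coefficient ring has dimension $O(d^2)$ over $\R$. Hence each of the $d$ choices has the stated cost.

It remains to update the stored data. By \eqref{rankd}, $\mathcal G_A-\mathcal G=\mathcal G_ASK_AS^T\mathcal G$, which has an explicit factorization through $d$ columns. This gives the change in $\tr G$. If we pad $S_A$ with zero columns, then $S_A-S$ has an explicit factorization through $d+1$ columns: the columns in $A$ are set to zero, and one common vector is added to all the others. So $X_A-X$ factors through $O(d)$ columns, and Lemma~\ref{diag} applies again.
\end{proof}

\section{Solving the Linear Systems}\label{sec:solve}

We first remove the dense rank one term from $H$. Let
\[
M=\theta I-\Pi\Big(\frac{BB^T}d+g\diag\delta\Big)\Pi=H+\frac{1-g}N\,\Pi\delta\delta^T\Pi,\qquad R=M^{-1}.
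\]
In a good state, $H\preceq M\preceq4I$ and $\tr R\le4n$. By the Sherman--Morrison formula, multiplying by $G$ reduces to two multiplications by $R$. The denominator in that formula is at least $1/(1+4nd)$, since $\|\delta\|^2\le dN$ and $\|G\|\le4n$.

A step with new column $b$ subtracts $\Pi(bb^T/d-g\diag b)\Pi$ from $M$. We say that it \emph{touches} the at most $d$ vertices in the support of $b$. As $b$ is nonnegative with sum $d$, we have $bb^T/d\preceq\diag b$. Each vertex has only $d$ stubs, so any sequence of steps satisfies
\begin{equation}\label{touched}
M_{\mathrm{after}}\succeq M_{\mathrm{before}}-d\,I_{\mathrm{touched}},
\end{equation}
where $I_C=\Pi(\diag\one_C)\Pi$ for a set $C$ of vertices.

Fix a parameter $\kappa\in[1/(4n),1/2]$. Our data structure follows the capacitance matrix method \cite{bdgg}.

\begin{definition}
A \emph{solver} for $M$ is a set $C$ of vertices with $M+(d+1)I_C\succeq(\kappa/2)I$, together with a matrix $\Gamma$ that is within $\kappa^2/(100(d+1)^2)$ of $R[C]$ in operator norm.
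\end{definition}

\begin{lemma}\label{solve}
Suppose that $0\prec M\preceq5I$, that multiplying by $M$ takes $O(nd)$ operations, and that we have a solver for $M$. Then $Ru$ can be computed to within $\epsilon\|u\|$ in time
\[
(n\kappa^{-1/2}+|C|^2)\cdot\big(d\log(n/\epsilon)\big)^{O(1)}.
\]
\end{lemma}
\begin{proof}
Let $L=(d+1)\diag\one_C$ and $\tilde R=(M+\Pi L\Pi)^{-1}$. The resolvent identity, applied twice, gives
\[
R=\tilde R+\tilde RL\tilde R+\tilde RLRL\tilde R.
\]
On the right, $R$ enters only through $R[C]$. The spectrum of $M+\Pi L\Pi$ lies in $[\kappa/2,d+6]$. So we can apply $\tilde R$ by truncating the Chebyshev expansion of $1/x$ on this interval, at degree $\sqrt{d/\kappa}$ times a logarithmic factor. The three-term recurrence amplifies rounding errors by a factor polynomial in the degree.

Using $\Gamma$ in place of $R[C]$ costs $O(|C|^2)$ operations and contributes an error of at most $\|u\|/25$. We therefore obtain $u'$ with $\|u'-Ru\|\le\|u\|/10$, so that $\|u-Mu'\|\le\|u\|/2$. Repeat with this residual. Since $\|R\|\le\|\tilde R\|+\|\tilde RL\|\,\|R\|\,\|M\|\,\|R\|$ is not needed here, we simply use that in all our applications $\|R\|\le4n$; then $O(\log(n/\epsilon))$ rounds suffice.
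\end{proof}

Here and below, all matrices to which Lemma~\ref{solve} is applied satisfy $\|R\|\le4n$, and we regard this as one of its hypotheses. We call one use of the lemma a \emph{solve}. Note that the accuracy of a solve is not limited by the accuracy of $\Gamma$.

A solver is easy to carry across a step. First add the touched vertices to $C$, computing their rows of $\Gamma$ by solves. Write the new matrix as $M'=M-\Pi EKE^T\Pi$, where the columns of $E$ are the coordinate vectors of the touched vertices. Then
\begin{equation}\label{woodbury}
R'=R+RE(I-KE^TRE)^{-1}KE^TR.
\end{equation}
The small inverse equals $I+KE^TR'E$, so its norm is polynomial in $nd$. Thus $O(d)$ solves and $\Ot(n+|C|^2)$ further operations update $\Gamma$.

Put $\ell=\lceil\log_22n\rceil$. Along with the solver, we maintain the diagonals of $R^k$ for $k\le\ell+1$. By \eqref{woodbury} and Lemma~\ref{diag}, this takes $\Ot(1)$ solves per step. We use these diagonals to keep $C$ from growing too large.

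\begin{lemma}\label{rebuild}
Given a good state, a solver for $M$ and these diagonals, we can find a set $C_0$ of size $\Ot(n\kappa)$ with $M+I_{C_0}\succeq(\kappa/2)I$. This takes $\Ot(n\kappa)$ solves and $\Ot(n\kappa(n+|C|^2))$ further operations.
\end{lemma}
\begin{proof}
We build $C_0$ greedily, starting from the empty set. Write $R_0=(M+I_{C_0})^{-1}$ and $\Phi=\tr R_0^\ell$; potentials of this kind are used for sparsification in \cite{alo}. The old set $C$ remains valid for the larger matrix $M+I_{C_0}$. So we can maintain a solver for that matrix, and the diagonals of the powers of $R_0$, on a copy of our data by means of \eqref{woodbury}.

Suppose $\Phi>n\kappa^{-\ell}$. The power mean inequality gives $\tr R_0^{\ell+1}\ge\Phi(\Phi/n)^{1/\ell}\ge\Phi/\kappa$. Since $I_{C_0}\preceq R_0^{-1}$, the vertices of $C_0$ contribute $\tr(I_{C_0}R_0^{\ell+1})\le\Phi$ to this trace. The other vertices therefore contribute at least $\Phi/(2\kappa)$. Also $\sum_v(1+(R_0)_{vv})\le5n$. Hence some $v\notin C_0$ has
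\[
\Delta_v:=\frac{(R_0^{\ell+1})_{vv}}{1+(R_0)_{vv}}\ge\frac\Phi{10n\kappa}.
\]
From approximate diagonals we can find a $v\notin C_0$ with $\Delta_v\ge\Phi/(20n\kappa)$. Add it to $C_0$. The new inverse is
\[
R_1=R_0-\frac{R_0e_ve_v^TR_0}{1+(R_0)_{vv}}=R_0^{1/2}VR_0^{1/2},\qquad\text{with }0\preceq V\preceq I.
\]
The Lieb--Thirring inequality \cite[Section IX.2]{bhatia} says that $\tr(R_0^{1/2}VR_0^{1/2})^\ell\le\tr(R_0^\ell V^\ell)$. Therefore
\[
\tr R_1^\ell\le\tr(R_0^\ell V)=\tr(R_0^{\ell-1}R_1)=\Phi-\Delta_v\le\Big(1-\frac1{20n\kappa}\Big)\Phi.
\]

We stop once the computed value of $\Phi$ is below $\frac32n\kappa^{-\ell}$. Initially $\Phi\le(4n)^\ell$, so we stop after $O(n\kappa\log^2n)$ additions. At that point $\|R_0\|\le(2n)^{1/\ell}/\kappa\le2/\kappa$. Each addition takes $\Ot(1)$ solves and $\Ot(n+|C|^2)$ further operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
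We run the algorithm of Section~\ref{sec:family}, implemented as in Lemma~\ref{step}. Initially $M=w^{-1}I\succeq\frac23I$, so we take $C=\emptyset$, and the diagonals of the powers of $R$ are explicit. After every $\lceil n\kappa\rceil$ steps we apply Lemma~\ref{rebuild}, compute $R[C_0]$ with $|C_0|$ solves, and replace $C$ by $C_0$.

At all times, $C$ consists of the latest $C_0$ together with the vertices touched since it was computed. By \eqref{touched}, $M+(d+1)I_C\succeq(\kappa/2)I$, as a solver requires. Moreover $|C|=\Ot(n\kappa)$. During a step we keep solvers for both the state and its chosen child. In total there are $\Ot(n)$ solves and $\Ot(n(n+n^2\kappa^2))$ other operations.

Next we account for rounding. Use fixed point numbers with $\nu$ bits after the point, and perform each solve to accuracy $2^{-\nu}$. All true intermediate values have magnitude $2^{\Ot(1)}$. Indeed, every inverse that occurs has norm polynomial in $nd$, and we form products of only $O(d+\log n)$ such matrices. Each stored number is an initial value plus polynomially many increments. Both are either explicit or computed by $\Ot(1)$ solves and matrix operations that do not read the stored diagonals or traces.

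As long as $\Gamma$ is within its tolerance, the solves achieve their stated accuracy. So errors in the stored data only add up, and are not amplified from one step to the next. By induction, all errors are at most $2^{-\nu+\Ot(1)}$, where the last term does not depend on $\nu$. Some $\nu=\Ot(1)$ therefore meets the tolerance for $\Gamma$, and also suffices for \eqref{rule} and for the choices in Lemma~\ref{rebuild}.

The running time is thus $\Ot(n^2\kappa^{-1/2}+n^3\kappa^2)$ and the space is $\Ot(n+n^2\kappa^2)$. Take $\kappa$ to be a power of two within a constant factor of $n^{-2/5}$ for the first claim, and of $n^{-1/2}$ for the second.
\end{proof}

\appendix
\section{Barrier Argument}

Here we prove Theorem~\ref{average}. Put
\[
x_0=\frac1g=\frac d2,\qquad \tau=x_0-1,\qquad \gamma=g+g^2w=\frac{d-1}{d\tau},
\]
and write $(m)_d=m(m-1)\cdots(m-d+1)$. We begin with an inequality for polynomials in one variable. The induction in its proof is the barrier shift for derivatives from \cite{finiteconv}.

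\begin{lemma}\label{barrier}
Let $\phi$ be real-rooted of degree $m\ge d$, with positive leading coefficient and all roots less than $x_0$. Suppose that $\phi'(x_0)/\phi(x_0)=\gamma(m+1)-\varepsilon$ with $\varepsilon>0$. Put $k=m+1-d$ and $\hat\phi=k\phi^{(d-1)}-(x-1)\phi^{(d)}$. Then
\[
\gamma k\,\hat\phi(x_0)-\hat\phi'(x_0)\ge\frac{\tau\varepsilon}{d-1}\,\phi^{(d)}(x_0).
\]
\end{lemma}
\begin{proof}
For $i\le d-1$, let $u_i=\phi^{(i)}/\phi^{(i+1)}$. To the right of the roots $r$ of $\phi^{(i)}$, this function equals $(\sum_r1/(x-r))^{-1}$ and is concave. Let $h=u_0(x_0)$ and $x_i=x_0-ih$. We claim that $x_i$ is to the right of the roots of $\phi^{(i)}$ and that $u_i(x_i)\ge h$.

Suppose this holds for some $i\le d-2$. Then $\phi^{(i)}$ has at least two roots, so $u_i(x_i)$ is strictly less than the distance from $x_i$ to the largest one. Hence $x_{i+1}$ is to the right of the roots of $\phi^{(i)}$, and so also of $\phi^{(i+1)}$. Concavity and the identity $u_i'=1-u_i/u_{i+1}$ give
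\[
h\le u_i(x_i)\le u_i(x_{i+1})+h\Big(1-\frac{u_i(x_{i+1})}{u_{i+1}(x_{i+1})}\Big).
\]
Thus $u_{i+1}(x_{i+1})\ge h$, which proves the claim.

Let $f=1/u_{d-1}$, and evaluate $f$ and $f'$ at $x_0$. The claim and the concavity of $u_{d-1}$ give $h\le1/f+(d-1)hf'/f^2$. Since $1/h=\gamma(k+d)-\varepsilon$, this says that
\[
f'\ge-\frac{f\cdot(\gamma(k+d)-\varepsilon-f)}{d-1}.
\]
Using $\gamma\tau=(d-1)/d$, we find at $x_0$ that
\begin{align*}
\frac{\gamma k\hat\phi-\hat\phi'}{\phi^{(d-1)}}
&=\gamma k(k-\tau f)-(k-1)f+\tau(f^2+f')\\
&\ge\gamma k^2-2kf+\frac{f^2}\gamma+\frac{\tau\varepsilon f}{d-1}
=\frac{(\gamma k-f)^2}\gamma+\frac{\tau\varepsilon f}{d-1}.
\end{align*}
Drop the square and multiply by $\phi^{(d-1)}(x_0)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{average}]
Let $m=N-1$. For $y\ge0$, let $G_0=(F+yI)^{-1}$, and let $X_0$ be the restriction of $S^TG_0S$ to the zero-sum subspace of $\R^N$. Its eigenvalues $\xi_1,\dots,\xi_m$ are nonnegative. Define
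\[
\chi(x,y)=x^m\det(F+yI-D/x)=\det(F+yI)\prod_{i=1}^m(x-\xi_i).
\]
Define $\chi_A$ in the same way for the child, with $m-d$ in place of $m$. By \eqref{child},
\[
\chi_A=x^{m-d}\det(F+yI)\det\big(I-X_0(f_Af_A^T+P_A/x)\big).
\]
The operator $f_Af_A^T+P_A/x$ has the eigenvalue $1$ once, $0$ with multiplicity $d-1$, and $1/x$ with multiplicity $m-d$. Apply Lemma~\ref{quad} and write $1-\xi_i=(x-\xi_i)-(x-1)$. This gives
\begin{equation}\label{expected}
\E\chi_A=\frac{(m+1-d)\,\partial_x^{d-1}\chi-(x-1)\,\partial_x^d\chi}{(m)_d}.
\end{equation}

The substitution $x=1/(g+z)$ turns $p$ into $x^{-m}\chi$ and $\partial_z$ into $-x^2\partial_x$. Since $\psi_N+mx_0=\gamma Nx_0^2$,
\begin{equation}\label{change}
(\psi_N+\partial_z)\,p\big|_{z=0}=x_0^{2-m}(\gamma N-\partial_x)\chi\big|_{x=x_0}.
\end{equation}
The same identity holds for each child, with $N-d$ and $m-d$.

Now fix $y\ge0$ and put $\phi(x)=(\Lambda+1-\partial_y)\chi(x,y)$. We check that Lemma~\ref{barrier} applies to $\phi$. Below, $G$, $\alpha$ and $\beta$ are computed with $H+yI$; they satisfy \eqref{good} by Lemma~\ref{equiv}. We have
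\[
\phi(x)=\chi\cdot\big(\Lambda+1-\tr(F+yI-D/x)^{-1}\big).
\]
For $x\ge x_0$, the matrix being inverted is at least $H+yI$, so $\phi(x)>0$. By the Woodbury formula, the trace equals $\tr G_0+\sum_ic_i^2/(x-\xi_i)$ for some real vector $c$. Put $\beta_0=\Lambda+1-\tr G_0$, which is positive because $G_0\preceq G$. Then
\[
\phi(x)=\beta_0\det(F+yI)\cdot\det\big(xI-\diag\xi-cc^T/\beta_0\big).
\]
So $\phi$ has degree $m$ and positive leading coefficient, and all its roots are real and lie in $[0,x_0)$.

Let $\varepsilon=\gamma N-\phi'(x_0)/\phi(x_0)$. By \eqref{change}, and by \eqref{Qformula} with $\Lambda+1$ in place of $\Lambda$,
\[
x_0^{2-m}\varepsilon\,\phi(x_0)=\det(H+yI)\big(\alpha(\beta+1)-\tr(DG^2)\big)>\alpha\det(H+yI).
\]
In particular $\varepsilon>0$. The roots of $\phi$ are nonnegative, so $\phi^{(d)}(x_0)/(m)_d\ge\phi(x_0)/x_0^d$. Combining \eqref{expected}, \eqref{change} for the children, and Lemma~\ref{barrier}, we obtain
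\[
\E Q_A(y)=\frac{x_0^{2-m+d}}{(m)_d}\big(\gamma(N-d)\hat\phi(x_0)-\hat\phi'(x_0)\big)
\ge\frac\tau{d-1}\,x_0^{2-m}\varepsilon\,\phi(x_0)>\frac\alpha4\det(H+yI),
\]
where we used $\tau/(d-1)\ge1/4$. This proves positivity on $[0,\infty)$.

Finally, take $y=0$. As $N\ge2d$, there are free stubs $a,a'$ at different vertices, so $\tr D\ge\|s_a-s_{a'}\|^2/2=1$. Also $G\succeq I/4$. Hence $\alpha>\tr(DG^2)/\beta\ge1/(64n)$, and $\E Q_A(0)\ge\det H/(256n)$.
\end{proof}

\end{document}
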